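\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hf}{\mathit{hf}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal entropy of symplectic mapping classes]{Minimal topological entropy of symplectic mapping classes on Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

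\begin{abstract}
Let $\phi$ be a compactly supported symplectic automorphism of a Weinstein manifold. Bae and Lee bounded its topological entropy from below by its categorical entropy. We prove that the infimum of the topological entropy in the symplectic mapping class of $\phi^k$, divided by $k$, converges to the growth rate of the geometric intersection numbers of Lefschetz thimbles. For braids acting on Milnor fibers of type $A$ in any dimension, we prove that the infimum in the class of $\phi$ itself is the categorical entropy. This equality fails in general: in every dimension $2n\geq 6$ there is a smoothly trivial class whose categorical entropy vanishes over every field, although all of its representatives have positive topological entropy.
\end{abstract}

\maketitle

\section{Introduction}
\label{section introduction}

\subsection{Introduction}
Let $W$ be a Weinstein manifold of finite type and of dimension $2n\geq4$, and let $\phi$ be a compactly supported symplectic automorphism of $W$. We write $\psi\sim\phi$ if $\psi$ and $\phi$ are joined by a compactly supported symplectic isotopy. The subject of this paper is the \emph{minimal entropy}
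\[h_{min}(\phi):=\inf_{\psi\sim\phi}h_{top}(\psi),\]
which measures the complexity forced by the symplectic mapping class of $\phi$.

On a surface, the corresponding number is computed by Thurston's theory \cite{FLP}. It is the exponential growth rate of the geometric intersection numbers of curves. For a pseudo-Anosov class, Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} showed that it is also the categorical entropy of the induced auto-equivalence of the Fukaya category.

In higher dimensions, let $h_{cat}(\phi)$ be the categorical entropy of the auto-equivalence that $\phi$ induces on the wrapped Fukaya category. Bae and Lee \cite[Theorem 4.1]{BL} proved that $h_{cat}(\phi)\leq h_{top}(\phi)$. They observed that equality cannot be expected, since only the left-hand side is invariant under isotopy. Their theorem gives
\begin{equation}
\label{eqn BL}
h_{cat}(\phi)\leq h_{min}(\phi),
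\end{equation}
and to this inequality the objection no longer applies. Two questions remain. Is \eqref{eqn BL} an equality? If it is not, which invariant of symplectic topology computes the entropy forced by a mapping class?

\begin{remark}
The earlier work that we know of bounds $h_{min}$ from below. Frauenfelder and Schlenk \cite{FS} estimated volume growth in the classes of Dehn twists by means of Floer homology. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} introduced barcode entropy, and their method underlies \eqref{eqn BL}. Gong, Wang and Xue \cite{GWX,GWX2} obtained positive entropy for products of Dehn twists. Kim and Kwon \cite{KK} showed that the growth rate of fixed point Floer homology is at most $h_{top}$, and Lee \cite{Lee} showed that it is at most $h_{cat}$. The questions above also require \emph{upper} bounds, that is, a way to construct symplectic automorphisms of small entropy in a prescribed class.
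\end{remark}

\subsection{Results}
\label{subsection results}
The invariant that we use is the direct analogue of Thurston's. Put $\log^+x:=\log\max\{x,1\}$.

\begin{definition}
\label{def geometric entropy}
A pair $(L_1,L_2)$ of properly embedded Lagrangian submanifolds of $W$ is \emph{good} if $L_1\cap L_2$ is compact. Its \emph{geometric intersection number} is
\[i(L_1,L_2):=\min\big\{|\chi(L_1)\cap L_2| \;:\; \chi\sim\id,\ \chi(L_1)\pitchfork L_2\big\}.\]
The \emph{geometric entropy} of $\phi$ is
\[h_{geo}(\phi):=\sup_{(L_1,L_2)\text{ good}}\ \limsup_{k\to\infty}\frac1k\log^+ i\big(\phi^k(L_1),L_2\big).\]
\end{definition}

Choose a Lefschetz fibration $W\to\C$ as in Section \ref{subsection Lefschetz}. Let $\Delta$ and $\nabla$ be the unions of the thimbles over the horizontal rays that leave the critical values to the right and to the left, respectively. Our main theorem holds for every $W$ and every $\phi$.

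\begin{thm}[=Theorem \ref{thm main}]
\label{thm main intro}
Both limits below exist, and
\[\lim_{k\to\infty}\frac1k\,h_{min}(\phi^k)\;=\;h_{geo}(\phi)\;=\;\lim_{k\to\infty}\frac1k\log^+ i\big(\phi^k(\Delta),\nabla\big).\]
Moreover, $h_{cat}(\phi)\leq h_{geo}(\phi)\leq h_{min}(\phi)$.
\end{thm}

\begin{proof}[Sketch of Proof]
The new ingredient is the upper bound of Theorem \ref{thm upper bound}. It says that $h_{min}(\phi)$ is at most $\log^+$ of the spectral radius of the matrix $\big(|\phi(\Delta_i)\cap\nabla_j|\big)$ formed by the individual thimbles.

The Hamiltonian flow of the imaginary part of the fibration is gradient-like, with unstable set $\Delta$ and stable set $\nabla$. If we compose $\phi$ with a long stretch of this flow, the recurrent dynamics embeds in the subshift defined by the matrix. The composition is not compactly supported, and once we cut the flow off, almost every escaping orbit comes back. We show that the returns cost arbitrarily little entropy. The reason is that, in a logarithmic compactification of the base, the cut-off flows converge to the original flow in the $C^\infty$-topology, where entropy is upper semicontinuous. The opposite inequality follows from Crofton's inequality and Yomdin's theorem, as in \cite{CGG,BL}.
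\end{proof}

Next, we return to \eqref{eqn BL}. Let $W$ be the completed Milnor fiber of type $A_m$ and dimension $2n\geq4$. The braid group on $m+1$ strands maps to its symplectic mapping class group, sending the generators to the Dehn twists along the standard chain of spheres \cite{KS}. For a braid $\beta$, let $\phi_\beta$ represent its image. Let $h(\beta)$ be the logarithm of the largest stretch factor in the Nielsen--Thurston decomposition of $\beta$, or $0$ if there is no pseudo-Anosov piece.

\begin{thm}[=Theorem \ref{thm braid}]
\label{thm braid intro}
With coefficients in $\Z/2$, every braid $\beta$ satisfies
\[h_{cat}(\phi_\beta)=h_{geo}(\phi_\beta)=h_{min}(\phi_\beta)=h(\beta).\]
In particular, $h_{cat}(\phi)=h_{min}(\phi)$ for every compactly supported symplectic automorphism $\phi$ of a four-dimensional Milnor fiber of type $A$.
\end{thm}

For instance, the class $\tau_A\tau_B^{-1}$ on the $A_2$-Milnor fiber, considered in \cite[Section 5.2]{BL}, has minimal entropy exactly $\log\frac{3+\sqrt5}{2}$ in every dimension. We also prove that $h_{cat}=h_{geo}$ for all automorphisms of Penner type on tree plumbings of dimension at least six (Theorem \ref{thm Penner}). In general, however, categorical entropy misses part of the forced dynamics.

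\begin{thm}[=Theorem \ref{thm gap}]
\label{thm gap intro}
For every $n\geq3$, there are a simply connected Weinstein manifold $W$ of dimension $2n$ with $c_1(W)=0$, and a compactly supported symplectic automorphism $\phi$ of $W$, such that
\begin{enumerate}
\item $\phi$ is smoothly isotopic to the identity with compact support,
\item $h_{cat}(\phi)=0$ over every field, and
\item $h_{min}(\phi)\geq h_{geo}(\phi)\geq4\log3$.
\end{enumerate}
\end{thm}

\subsection{Further questions}
Theorem \ref{thm main intro} determines $h_{min}(\phi^k)$ up to an error $o(k)$. We do not know whether $h_{min}(\phi)=h_{geo}(\phi)$ always holds, as it does in Theorem \ref{thm braid intro}. Nor do we decide whether the infimum in Theorem \ref{thm braid intro} is attained. Finally, the entropy in Theorem \ref{thm gap intro} is detected by Floer cohomology with twisted coefficients. It would be interesting to know whether some enrichment of the Fukaya category always recovers $h_{geo}$.

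\subsection{Structure of the paper}
Section \ref{section preliminaries} collects the known results that we use. Section \ref{section fitted} constructs representatives of controlled entropy, and Section \ref{section geometric vs topological} deduces Theorem \ref{thm main intro}. Section \ref{section examples} treats automorphisms of Penner type and proves Theorem \ref{thm gap intro}. Section \ref{section Milnor} proves Theorem \ref{thm braid intro}.

\subsection{Acknowledgment}
Composing a diffeomorphism with a gradient flow in order to obtain a subshift is an idea of Smale \cite{Smale} and of Shub and Sullivan \cite{SS}. Their maps have sinks and sources, so they cannot be symplectic. Lemma \ref{lem lower bound} is the argument of \cite{CGG,BL}. The use of twisted coefficients to see what ordinary Floer theory misses appears, for example, in \cite{Siegel}, and the rank estimate in Section \ref{subsection second example} follows Keating \cite{Keating}. The slowing down in Lemma \ref{lem plane} is in the spirit of Gerber and Katok \cite{GK}, and the local model in Section \ref{subsection lift} is a variant of Seidel's \cite{SeidelLES}.

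\section{Preliminaries}
\label{section preliminaries}
Unless stated otherwise, maps are $C^\infty$. Weinstein manifolds are complete, of finite type, and of dimension $2n\geq4$. Thus $H^1_c(W;\R)\cong H_{2n-1}(W;\R)=0$. It follows that compactly supported symplectic automorphisms are exact, and that compactly supported symplectic isotopies are generated by compactly supported Hamiltonians. Our sign convention is $\iota_{X_H}\omega=dH$. We write $\Rad(M)$ for the spectral radius of a matrix $M$.

\subsection{Lefschetz fibrations}
\label{subsection Lefschetz}
By Giroux and Pardon \cite{GP}, $W$ is symplectomorphic to the completed total space of an exact Lefschetz fibration whose fiber is a Weinstein domain $F$. The standard construction of a fibration from its vanishing cycles \cite[Section 1]{SeidelLES}, \cite[Section 16]{SeidelBook} gives a map $\pi:W\to\C$ with the following properties. Here $\omega_\C$ is the standard area form and $\alpha$ is the contact form on $\partial F$.
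\begin{enumerate}
\item[(L1)] Away from finitely many critical points $x_1,\dots,x_m$, the fibers are symplectic, and $D\pi$ preserves orientation on their symplectic orthogonal complements. Near $x_j$ there are Darboux coordinates $(u,v)\in\R^n\times\R^n$ in which
\[\pi=w_j+\tfrac12\textstyle\sum_l(u_l+\sqrt{-1}\,v_l)^2.\]
The critical values $w_j$ have distinct imaginary parts.
\item[(L2)] A closed subset of $W$ is identified with $\C\times[1,\infty)\times\partial F$. On it, $\pi$ is the first projection and $\omega=\omega_\C+d(r\alpha)$. On the closure of its complement, $\pi$ is proper, and there we put $r=1$.
\item[(L3)] For some $R_0>1$, the set $\{|\pi|\geq R_0\}$ is identified with $[R_0,\infty)\times N$, where $N\to S^1$ is the mapping torus of the total monodromy. On it, $\pi$ is the obvious map in polar coordinates and $\omega=\pi^*\omega_\C+\omega_N$, where $\omega_N$ is induced by the symplectic form of the fiber.
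\end{enumerate}
In the construction, one adds $\pi^*\omega_\C$ to a form that is standard near $x_j$. The added term is $O(|u|^2+|v|^2)$. Cutting off a primitive of it near $x_j$ is a $C^0$-small exact change of $\omega$, and this gives the coordinates in (L1).

\subsection{Topological entropy}
\label{subsection topological entropy}
The topological entropy of a compactly supported diffeomorphism is that of its restriction to any compact invariant set containing the support. We use the following facts about diffeomorphisms $f$ of compact manifolds and their compact invariant subsets.
\begin{enumerate}
\item[(E1)] (Variational principle.) $h_{top}(f)$ is the supremum of the entropies of the ergodic measures. Hence, if a family of compact invariant sets covers all recurrent points, $h_{top}(f)$ is the supremum of the entropies of $f$ on these sets.
\item[(E2)] (Yomdin \cite{Yomdin}.) For a compact submanifold $Y$, we have $\limsup_k\frac1k\log\vol(f^k(Y))\leq h_{top}(f)$.
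\item[(E3)] (Yomdin \cite{Yomdin}, Newhouse \cite{Newhouse}.) On a closed manifold, $h_{top}$ is upper semicontinuous in the $C^\infty$-topology. By doubling a compact domain, the same holds for diffeomorphisms of an open manifold that are supported in a fixed compact set.
\item[(E4)] (Ruelle \cite{Ruelle}.) The entropy of an ergodic measure is at most the sum of its positive Lyapunov exponents.
\item[(E5)] (Bowen \cite[Theorem 17]{Bowen}.) If $f'$ is a factor of $f$, then $h_{top}(f)$ is at most $h_{top}(f')$ plus the supremum of the entropies of $f$ along the fibers of the factor map.
\item[(E6)] Entropy is additive for products. A flow satisfies $h_{top}(f^t)=|t|\,h_{top}(f^1)<\infty$, and a flow on a surface has zero entropy \cite{Young}.
\end{enumerate}

\subsection{Floer theory and categorical entropy}
Let $G$ be a split-generator of the triangulated wrapped Fukaya category of $W$ over a field. For an object $L$, let $\delta(L)$ be the least number of shifted copies of $G$ in an iterated cone having $L$ as a summand. Following \cite{DHKK},
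\[h_{cat}(\phi):=\lim_{k\to\infty}\frac1k\log^+\delta\big(\phi^k(G)\big).\]
It satisfies $h_{cat}(\phi^k)=k\,h_{cat}(\phi)$ for $k\geq1$. We need three further facts.
\begin{enumerate}
\item[(F1)] If $S$ is a Lagrangian sphere and $L$ is any object, then
\[\limsup_{k\to\infty}\frac1k\log^+\dim HF\big(S,\phi^k(L)\big)\leq h_{cat}(\phi).\]
Indeed, $\dim HF(S,-)$ is subadditive in exact triangles, so the dimension on the left is at most $\delta(L)\,\delta(\phi^k(G))\dim HF(S,G)$.
\item[(F2)] There is a good pair $(G_0,G_1)$ of finite unions of Lagrangian disks with cylindrical ends such that $h_{cat}(\phi)=\limsup_k\frac1k\log^+\dim HF(G_0,\phi^k(G_1))$. See \cite[proof of Theorem 4.1]{BL}.
\item[(F3)] Let $n\geq3$ and $c_1(W)=0$. For the Dehn twist $\tau_S$ along a Lagrangian sphere $S$, and for graded Lagrangian spheres $L_0,L_1$, there is a long exact sequence
\[HF^*(S,L_1)\otimes HF^*(L_0,S)\to HF^*(L_0,L_1)\to HF^*(L_0,\tau_S(L_1))\xrightarrow{[1]},\]
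and $\tau_S(S)=S[1-n]$. See \cite{SeidelLES} and \cite[Corollary 17.17]{SeidelBook}. The $L_i$ may also be disks with disjoint cylindrical ends. Indeed, capping them off with Weinstein handles does not change the Floer complexes.
\end{enumerate}

\section{Fitted representatives}
\label{section fitted}
The goal of this section is the upper bound in Theorem \ref{thm upper bound}. We first build a map whose support is not compact and whose recurrent dynamics is known. Then we make its support compact.

\subsection{A gradient-like Hamiltonian flow}
Let $\chi^t$ be the Hamiltonian flow of $H:=\im\pi$. The vector field $X_H$ is symplectically orthogonal to the fibers. By (L1), it projects to a positive multiple of $\partial/\partial\re z$ at every regular point. In the regions (L2) and (L3), which cover the complement of a compact set, the multiple is $1$. Thus the flow is complete, it preserves $H$ and $r$, and $\re\pi$ increases strictly along its nonconstant orbits. In particular, a half-orbit that stays in a compact set converges to a critical point. Near $x_j$ we have
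\begin{equation}
\label{eqn linear flow}
\chi^t(u,v)=(e^tu,e^{-t}v),\qquad \re(\pi-w_j)=\tfrac12\big(|u|^2-|v|^2\big).
\end{equation}

Let $\Delta_j$ and $\nabla_j$ be the unstable and stable manifolds of $x_j$. They are the Lefschetz thimbles over the rays $w_j+\R_{\geq0}$ and $w_j+\R_{\leq0}$. Put $\Delta=\bigcup_j\Delta_j$ and $\nabla=\bigcup_j\nabla_j$. Since $\Delta\cap\nabla=\{x_1,\dots,x_m\}$, the pair $(\Delta,\nabla)$ is good.

In the rest of this section, we assume that $\phi(\Delta)\pitchfork\nabla$, and we set
\[M_\phi:=\big(|\phi(\Delta_i)\cap\nabla_j|\big)_{1\leq i,j\leq m}.\]
Fix $a>1$ so large that the interior of the compact set
\[K:=\{|\re\pi|\leq a,\ |\im\pi|\leq a,\ r\leq a\}\]
contains the critical points and the support of $\phi$. For $T>0$, define
\[g:=\phi\circ\chi^T,\qquad \Lambda_T:=\bigcap_{k\in\Z}g^k(K).\]

\begin{lem}
\label{lem horseshoe}
Every recurrent point of $g$ lies in $\Lambda_T$. If $T$ is large enough, then
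\[h_{top}(g|_{\Lambda_T})\leq\log^+\Rad(M_\phi).\]
\end{lem}

\begin{proof}
We have $\phi(K)=K$. If $y\in K$ and $g(y)\notin K$, then $\re\pi(g(y))>a$, and the orbit never returns to $K$. So a forward orbit eventually stays outside $K$ or eventually stays in $K$. In the first case, $\re\pi$ eventually increases strictly, and the orbit is not recurrent. In the second case, a recurrent orbit lies entirely in $K$. This proves the first assertion.

The set $P:=\phi(\Delta)\cap\nabla$ is finite. For $p\in P$, define $s(p)$ and $t(p)$ by $p\in\phi(\Delta_{s(p)})\cap\nabla_{t(p)}$. The subshift
\[\Sigma:=\big\{(p_k)\in P^\Z: t(p_k)=s(p_{k+1})\text{ for all }k\big\}\]
has entropy $\log^+\Rad(M_\phi)$. We will embed $\Lambda_T$ in $\Sigma$.

If $y\in\Lambda_T$, the flow segments $\chi^{[0,T]}(y)$ and $\chi^{[-T,0]}(\phi^{-1}(y))$ have their endpoints in $K$, so they lie in $K$. Therefore, as $T\to\infty$, the sets $\Lambda_T$ accumulate only on $P$. For large $T$, each orbit $(y_k)$ in $\Lambda_T$ thus has an itinerary $(p_k)\in P^\Z$, with $y_k$ as close to $p_k$ as we wish. We have $H(y_k)=H(\phi^{-1}(y_{k+1}))$, and the numbers $H(x_j)$ are distinct. Hence $t(p_k)=s(p_{k+1})$. This defines a continuous equivariant map $\Lambda_T\to\Sigma$, and it remains to prove that it is injective.

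Fix boxes $B_j=\{|u|\leq c,\ |v|\leq c\}$ in the charts of (L1). Choose $\tau>0$ such that, for all $p\in P$,
\[\chi^{-\tau}(\phi^{-1}(p))=(u_p,0)\in B_{s(p)},\qquad\chi^\tau(p)=(0,v_p)\in B_{t(p)},\qquad |u_p|,|v_p|<c/2.\]
Near $(u_p,0)$, write $\chi^\tau\circ\phi\circ\chi^\tau$ as $(u,v)\mapsto(u',v')$. Transversality at $p$ says that $\partial u'/\partial u$ is invertible at $(u_p,0)$. By the implicit function theorem, the graph of this map is locally given by
\[(u,v')=\Gamma_p(u',v),\]
where $\Gamma_p$ is defined near $(0,0)$. Let $C$ be a Lipschitz constant for all the $\Gamma_p$, with respect to the norm $\max\{|u|,|v|\}$. None of these choices depends on $T$.

Let $(y_k)$ be an orbit with itinerary $(p_k)$, and put $j=t(p_k)$. The flow segment from $\chi^\tau(y_k)$ to $\chi^{T-\tau}(y_k)$ starts near $(0,v_{p_k})$ and ends near $(u_{p_{k+1}},0)$. We claim that it stays in $B_j$ when $T$ is large. By \eqref{eqn linear flow}, it could only leave at a point where $|u|=c$ and $|v|$ is small. There $\re(\pi-w_j)$ is close to $c^2/2$, while at the end of the segment it is less than $c^2/8$. This contradicts the monotonicity of $\re\pi$.

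Put $S=T-2\tau$. By the claim, the segment runs from a point $(e^{-S}u_k,v_k)$ to the point $(u_k,e^{-S}v_k)$, and
\[(u_k,v_{k+1})=\Gamma_{p_{k+1}}\big(e^{-S}u_{k+1},\,e^{-S}v_k\big)\qquad\text{for all }k\in\Z.\]
For two orbits with the same itinerary, the supremum $D<\infty$ of the distances between the corresponding pairs $(u_k,v_k)$ therefore satisfies $D\leq Ce^{-S}D$. If $T$ is large, then $D=0$.
\end{proof}

\subsection{Closing up the flow}

\begin{lem}
\label{lem closing}
For all $T>0$ and $\epsilon>0$, there is $\psi\sim\phi$ with $h_{top}(\psi)\leq h_{top}(g|_{\Lambda_T})+\epsilon$.
\end{lem}

\begin{proof}
Choose a compactly supported function $h:\C\to\R$ that equals $\im z$ on the unit disk, and let $V:\C\to\C$ be its Hamiltonian vector field. For $R\geq R_0$, put $h_R(z)=R\,h(z/R)$, and put $h_\infty(z)=\im z$. The Hamiltonian vector field of $h_R$ is $V(z/R)$. Let $X_R$ be the Hamiltonian vector field of $h_R\circ\pi$. It preserves $r$, and it equals $X_\infty=X_H$ on $\{|\pi|\leq R\}$.

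\smallskip
\emph{Step 1: the base direction.}
Choose a function $\zeta(r)\geq0$ that equals $1$ for $r\leq a$ and $0$ for $r\geq a+1$. For $R\leq\infty$, let $g_R$ be the time-$T$ map of $\zeta(r)X_R$ followed by $\phi$. These maps need not be symplectic where $r>a$, and we use them only to estimate entropy.

In the region (L3), write $\pi=e^{\ell+\sqrt{-1}\theta}$, and use
\[s:=1/\ell=1/\log|\pi|\]
as the first coordinate. Allowing $s$ to take values in $(-1,0]$ as well, we obtain a manifold $W^+=W\cup\big((-1,0]\times N\big)$. Let $\Theta$ be the lift of $\partial_\theta$ to $N$ that spans the kernel of $\omega_N$. For $s>0$, we have
\[X_R=-s^2A_R\,\partial_s+B_R\,\Theta,\qquad A_R+\sqrt{-1}\,B_R=e^{-\ell-\sqrt{-1}\theta}\,V\big(e^{\ell-\log R+\sqrt{-1}\theta}\big),\]
where the last factor is $1$ if $R=\infty$. The function $V$ is constant near $0$ and has compact support. Hence every derivative of $A_R$ and $B_R$ in $(\ell,\theta)$ is $O(e^{-\ell})$, uniformly in $R$. Since $\partial_s=-\ell^2\partial_\ell$, their derivatives of order $d$ in $(s,\theta)$ are
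\begin{equation}
\label{eqn flat}
O\big(\ell^{2d}e^{-\ell}\big),\quad\text{uniformly in }R\leq\infty.
\end{equation}
It follows that $\zeta X_R$ extends by zero to a smooth vector field on $W^+$. All these extensions are supported in the closure of $\{r\leq a+1\}\subset W$ in $W^+$, which is compact. Moreover, $X_R-X_\infty$ is supported in $\{\ell\geq\log R\}$. By \eqref{eqn flat}, $\zeta X_R\to\zeta X_\infty$ in the $C^\infty$-topology of $W^+$. Consequently $g_R\to g_\infty$ in that topology.

The map $g_\infty$ is the identity on $W^+\setminus W$, and it equals $g$ on the invariant set $\{r\leq a\}\subset W$. On $\{r>a\}\subset W$, it translates the factor $\C$ by $T\zeta(r)$. By Lemma \ref{lem horseshoe}, every recurrent point of $g_\infty$ is fixed or lies in $\Lambda_T$. By (E1) and (E3), we can fix a finite $R$ such that
\begin{equation}
\label{eqn inner part}
h_{top}(g_R)\leq h_{top}(g_\infty)+\epsilon=h_{top}(g|_{\Lambda_T})+\epsilon.
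\end{equation}

\emph{Step 2: the fiber direction.}
Choose a function $\eta(r)$ that equals $1$ for $r\leq a$ and $0$ for large $r$. Let $\psi$ be the time-$T$ map of the Hamiltonian $\eta(r)\cdot(h_R\circ\pi)$ followed by $\phi$. This Hamiltonian has compact support, so $\psi\sim\phi$. On the invariant set $\{r\leq a\}$ we have $\psi=g_R$, and \eqref{eqn inner part} applies.

On $\{r\geq a\}$, the map $\phi$ is the identity, and both $r$ and $h_R\circ\pi$ are preserved by $\psi$. On a common level set of these two functions, $\psi$ is the restriction of a product. One factor is the time-$T\eta(r)$ map of the planar flow of $h_R$. The other is the Reeb flow of $\alpha$ for the time $\pm T\eta'(r)h_R$. By (E1) and (E6), the entropy of $\psi$ on $\{r\geq a\}$ is at most a constant multiple of $T\max|h_R|\max|\eta'|$. This is less than $\epsilon$ if $\eta$ decreases slowly enough.
\end{proof}

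Lemmas \ref{lem horseshoe} and \ref{lem closing} prove the following theorem.

\begin{thm}
\label{thm upper bound}
If $\phi(\Delta)$ is transverse to $\nabla$, then $h_{min}(\phi)\leq\log^+\Rad(M_\phi)$.
\end{thm}

\section{Geometric vs topological entropy}
\label{section geometric vs topological}
In this section, $\phi$ is again arbitrary. We start with the lower bound.

\begin{lem}
\label{lem lower bound}
If $k\geq1$ and $\psi\sim\phi^k$, then $k\,h_{geo}(\phi)\leq h_{top}(\psi)$.
\end{lem}

\begin{proof}
Let $(L_1,L_2)$ be a good pair. Choose a compact domain $K\subset W$, with boundary transverse to $L_1$, whose interior contains $L_1\cap L_2$ and the supports of $\phi$ and $\psi$. For $j=qk+l$ with $0\leq l<k$, put $L^j:=\phi^l\psi^q(L_1)$. Then $L^j$ is Hamiltonian isotopic to $\phi^j(L_1)$ with compact support, and it agrees with $L_1$ outside $\Int(K)$.

Choose compactly supported functions $H_1,\dots,H_d$ whose Hamiltonian vector fields span the tangent space at every point of a neighborhood of $K$. Let $\chi_s$ be the time-one map of $\sum s_iH_i$, and define $\Psi(s,y)=\chi_s(y)$ on $B\times L_2$, where $B\subset\R^d$ is a closed ball around $0$. If $B$ is small, $\Psi$ is a submersion along the compact set $\Psi^{-1}(K)$, and $\chi_s(L_2)\cap L^j\subset\Int(K)$ for all $s\in B$ and all $j$. By Sard's theorem, $\chi_s(L_2)\pitchfork L^j$ for almost all $s$. Therefore
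\[\vol(B)\cdot i\big(\phi^j(L_1),L_2\big)\leq\int_B|\chi_s(L_2)\cap L^j|\,ds\leq\vol\big(\Psi^{-1}(L^j)\big)\leq C\,\vol(L^j\cap K).\]
The second inequality is the area formula for the projection $\Psi^{-1}(L^j)\to B$. The third is the coarea formula for the fixed submersion $\Psi$, so $C$ does not depend on $j$. Finally, $\vol(L^j\cap K)\leq C'\vol(\psi^q(L_1\cap K))$, and (E2) completes the proof.
\end{proof}

\begin{thm}[=Theorem \ref{thm main intro}]
\label{thm main}
For every $\phi$,
\[\lim_{k\to\infty}\frac{h_{min}(\phi^k)}k=\inf_{k\geq1}\frac{h_{min}(\phi^k)}k=h_{geo}(\phi)=\lim_{k\to\infty}\frac1k\log^+ i\big(\phi^k(\Delta),\nabla\big).\]
Moreover, $h_{cat}(\phi)\leq h_{geo}(\phi)\leq h_{min}(\phi)$.
\end{thm}

\begin{proof}
Choose $\psi\sim\phi^k$ such that $\psi(\Delta)$ meets $\nabla$ transversely in $i(\phi^k(\Delta),\nabla)$ points. The spectral radius of $M_\psi$ is at most the sum of its entries. By Lemma \ref{lem lower bound}, and by Theorem \ref{thm upper bound} applied to $\psi$,
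\[h_{geo}(\phi)\leq\frac1k\,h_{min}(\phi^k)\leq\frac1k\log^+ i\big(\phi^k(\Delta),\nabla\big)\qquad\text{for all }k\geq1.\]
The upper limit of the right-hand side is at most $h_{geo}(\phi)$, by Definition \ref{def geometric entropy}. This proves the equalities, and the case $k=1$ gives $h_{geo}\leq h_{min}$. Applying \eqref{eqn BL} to $\phi^k$ and letting $k\to\infty$ gives $h_{cat}\leq h_{geo}$.
\end{proof}

\section{Examples}
\label{section examples}
We discuss two families of examples. In the first, $h_{cat}=h_{geo}$. In the second, $h_{cat}=0<h_{geo}$.

\subsection{The first example}
Let $S_1,\dots,S_l\subset W$ be pairwise transverse Lagrangian spheres without triple points. Put $\Omega_{ij}=|S_i\cap S_j|$ for $i\neq j$, and $\Omega_{ii}=0$. Define a matrix $Q_j$ by $(Q_jv)_i=v_i+\Omega_{ij}v_j$. To a word
\[\phi=\tau_{S_{j_1}}^{\pm1}\circ\cdots\circ\tau_{S_{j_e}}^{\pm1}\]
we associate the matrix $Q=Q_{j_1}\cdots Q_{j_e}$. Note that $\Rad(Q)\geq1$.

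\begin{prop}
\label{prop words}
For any $W$ and any choice of signs, $h_{geo}(\phi)\leq\log\Rad(Q)$.
\end{prop}

\begin{proof}
Perturb $\nabla$ so that it is in general position with respect to the spheres. Let $L$ be a Lagrangian that agrees with $\Delta$ outside a compact set, in general position with respect to $\nabla$ and the spheres. Put $v(L)=(|L\cap S_i|)_i$.

As in \cite{SeidelLES}, choose a Weinstein neighborhood of $S_j$ in which $L$, $\nabla$ and the other spheres are unions of distinct cotangent fibers. We may assume that no base point of a fiber in $L$ is antipodal to another of the base points. Represent $\tau_{S_j}^{\pm1}$ by a model twist $\tau$ in this neighborhood whose angle function is strictly monotone where it is nonzero. The image under $\tau$ of the fiber over $x$ meets the zero section once, and it meets the fiber over each $y\neq\pm x$ once. These intersections are transverse. Hence
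\[v(\tau(L))=Q_j\,v(L),\qquad|\tau(L)\cap\nabla|=|L\cap\nabla|+v_j(L)\,|S_j\cap\nabla|.\]
We apply this to one letter at a time, restoring general position by a small Hamiltonian isotopy at each step. We obtain $i(\phi^k(\Delta),\nabla)\leq C\sum_{j=0}^k\|Q^j\|$, and Theorem \ref{thm main} gives the claim.
\end{proof}

Now let $W$ be the plumbing of copies of $T^*S^n$ along a tree. Divide the zero sections into two families $\{A_i\}$ and $\{B_j\}$, each consisting of disjoint spheres. A word in the $\tau_{A_i}$ and the $\tau_{B_j}^{-1}$ is of \emph{Penner type} \cite[Definition 5.1]{BL}. The categorical entropy of such words was computed in \cite{BCJKL}. We include the short argument for the inequality that we need.

\begin{thm}
\label{thm Penner}
If $n\geq3$ and $\phi$ is of Penner type, then over any field
\[h_{cat}(\phi)=\lim_{k\to\infty}\frac1k\,h_{min}(\phi^k)=\log\Rad(Q).\]
\end{thm}

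\begin{proof}
Since the plumbing graph is a tree, we can grade the spheres so that each $HF^*(A_i,B_j)$ is concentrated in degree $1$. Then $HF^*(B_j,A_i)$ is concentrated in degree $n-1$. From now on, take degrees modulo $n-1\geq2$. Call $L$ \emph{pure} if all $HF^*(A_i,L)$ lie in degree $1$ and all $HF^*(B_j,L)$ lie in degree $0$. Let $d(L)$ be the vector of dimensions of these groups.

Let $L$ be pure. In the sequence (F3) for $(S,L_0,L_1)=(A_i,B_j,L)$, the first term lies in degree $1$ and the second in degree $0$, so the first map vanishes. In the sequence for $(B_j,A_i,\tau_{B_j}^{-1}(L))$, the first and third terms lie in degree $1$, so the connecting map vanishes. A twist does not change the Floer cohomology with the spheres of its own family, up to a shift by $n-1$. Thus each letter of $\phi$ preserves purity and multiplies $d(L)$ by its matrix.

Suitably graded cocores are pure, and their vectors $d(L)$ form the standard basis. By (F1), $h_{cat}(\phi)\geq\log\Rad(Q)$. Theorem \ref{thm main} and Proposition \ref{prop words} give the remaining inequalities.
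\end{proof}

\subsection{The second example}
\label{subsection second example}
Let $n\geq3$. We construct two Lagrangian spheres whose Floer cohomology vanishes over every field, but does not vanish with twisted coefficients.

Consider the exterior of the connected sum of two trefoils, as a subset of $\R^3$. Let $X\subset S^n$ be its product with $D^{n-3}$, with rounded corners. Let $\nu\subset\Int(X)$ be a closed tubular neighborhood of a meridian, and put
\[U=X\setminus\Int(\nu),\qquad\partial_-U=\partial\nu,\qquad\partial_+U=\partial X.\]
The manifold $U$ is connected. For a field $\K$ and $t\in\K^\times$, let $\xi_t$ be the rank one local system on $X$ with monodromy $t$ around the meridian. The homology of the infinite cyclic cover of $(X,\nu)$ is the Alexander module $\big(\Z[t^{\pm1}]/(t^2-t+1)\big)^2$, in degree one. By excision and universal coefficients,
\begin{equation}
\label{eqn Alexander}
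\dim H_*(U,\partial_-U;\xi_t)=\begin{cases}4&\text{if }t^2-t+1=0,\\0&\text{otherwise.}\end{cases}
\end{equation}

Enlarge $U$ to $U'\subset S^n$ by an outer collar $\partial U\times[0,1]$ with coordinate $\sigma$. Define a Lagrangian in $T^*S^n$ as follows. Over $U$, it is the zero section. Over $\partial_\pm U\times[0,1]$, it is the product of the zero section of $T^*\partial_\pm U$ with a smooth curve in the $(\sigma,p_\sigma)$-plane. This curve leaves the $\sigma$-axis at $0$ with infinite order of tangency, is the graph of a function of sign $\pm$ over $(0,1)$, and ends in the ray $\{\sigma=1,\ \pm p_\sigma\geq1\}$.

This Lagrangian meets the boundary of a large disk bundle $D\subset T^*S^n$ in a Legendrian copy of $\partial U'$. Attach the cotangent bundle of $S^n\setminus\Int(U')$ along it. A Morse function on $S^n\setminus\Int(U')$ expresses this as a sequence of Weinstein handle attachments; see \cite[Section 2]{EGL}. Let $W$ be the completion of the result. It contains the zero section $A$, and a second Lagrangian sphere $B^0$ obtained by closing up our Lagrangian. We have $A\cap B^0=U$, and there is a diffeomorphism $B^0\to A$ that is the identity on $U$. The inclusion $A\cup B^0\subset W$ is a homotopy equivalence. Hence $W$ is simply connected. The restriction of $TW$ to $A\cup B^0$ is the pullback of $TS^n\otimes\C$ under the folding map, so $c_1(W)=0$.

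Near $U$, the sphere $B^0$ is the graph of $df_0$, where $f_0$ vanishes on $U$ and has no other critical points. Let $f_1$ be a Morse function on $U'$ that equals $\pm(1+\sigma)$ on the collars. Replace $f_0$ by $f_0+\epsilon f_1$ near $U$, cutting off the perturbation where $df_0\neq0$. For small $\epsilon>0$, this gives a Lagrangian sphere $B$ that meets $A$ transversely at the critical points of $f_1$.

All action differences are $O(\epsilon)$. By Gromov compactness, the Floer strips of $(A,B)$ stay in any given neighborhood of $U$ once $\epsilon$ is small. Since $f_0$ vanishes to infinite order along $U$, in a small such neighborhood $B$ is the graph of the differential of a function that extends to a $C^3$-small function on $S^n$. By Floer's theorem \cite{Floer}, for a suitable almost complex structure, the strips correspond to the gradient lines of $f_1$ in $U$. So $CF(A,B)$ is the Morse complex of $(U,\partial_-U)$, up to duality and shift. The spin structures of $A$ and $B$ agree over $U$, so no local system of signs appears. By \eqref{eqn Alexander} with $t=1$,
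\begin{equation}
\label{eqn HF vanishes}
HF(A,B;\K)=0\qquad\text{for every field }\K.
\end{equation}

We now twist the coefficients. Let $t\in\F_4$ satisfy $t^2+t+1=0$. The local system $\xi_t$ gives a class in $H^1(B\cap D;\F_4^\times)$. It extends over $A\cup(B\cap D)$, because $A\cap B$ is finite. Let $P$ be an open regular neighborhood of $A\cup B$, and let
\[\mathfrak b\in H^2\big(D,A\cup(B\cap D);\F_4^\times\big)\cong H^2(W,P;\F_4^\times)\]
be the coboundary of the extension. The isomorphism holds since $W$ deformation retracts onto $D\cup B$.

For Lagrangian spheres $L_0,L_1\subset P$, count each Floer strip $u$ with the weight $\mathfrak b([u])\in\F_4^\times$. Let $\hf(L_0,L_1)$ be the dimension over $\F_4$ of the resulting cohomology. This is Floer cohomology with coefficients in a rank one local system on the space of paths from $L_0$ to $L_1$. The usual continuation maps therefore give
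\begin{equation}
\label{eqn twisted bound}
\hf(L_0,L_1)\leq i(L_0,L_1).
\end{equation}
The number $\hf$ is invariant under Hamiltonian isotopies in $P$, and it is symmetric by duality. It does not change if we apply to both arguments an automorphism supported in $P$, since such a map acts trivially on $H_2(W,P)$. For the pair $(A,B)$, the weight of a strip is the holonomy along its boundary. So the twisted complex is the Morse complex with coefficients in $\xi_t^{\pm1}$, and \eqref{eqn Alexander} gives
\begin{equation}
\label{eqn four}
\hf(A,B)=4.
\end{equation}
We take $\tau_A$ and $\tau_B$ to be supported in $P$.

\begin{lem}
\label{lem twisted sequence}
For $S\in\{A,B\}$ and Lagrangian spheres $L_0,L_1\subset P$,
\[\hf\big(L_0,\tau_S^{\pm1}(L_1)\big)+\hf(L_0,L_1)\geq\hf(L_0,S)\,\hf(S,L_1).\]
\end{lem}

\begin{proof}
It suffices to check that Seidel's proof of the exact sequence in characteristic two \cite[Section 3]{SeidelLES} holds with weights. The case of $\tau_S^{-1}$ then follows by replacing $L_1$ with $\tau_S^{-1}(L_1)$.

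That proof defines two chain maps, and a null-homotopy of their composition, by counting holomorphic sections of Lefschetz fibrations with fiber $W$. These fibrations are products away from a neighborhood of $S$ in the fiber, and all boundary conditions lie in $P$. So each section has a class in $H_2(W,P)$, and we weight it by $\mathfrak b$. The weights are constant in families and multiplicative under gluing. Hence the chain map and chain homotopy identities still hold.

Exactness is then deduced, using the action filtration, from the fact that the low energy parts of the two maps form a short exact sequence. The energy threshold can be made as small as we like by making the twist thin. The boundary conditions and the support of the twist stay in a fixed compact subset of $P$. By monotonicity, the low energy sections then stay in $P$, so they have weight $1$. Thus the low energy parts are the same as in the unweighted case, and the same argument gives exactness.
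\end{proof}

\begin{thm}[=Theorem \ref{thm gap intro}]
\label{thm gap}
The commutator $\phi=\tau_B^{-1}\tau_A^{-1}\tau_B\tau_A$ is smoothly isotopic to the identity with compact support. It satisfies $h_{cat}(\phi)=0$ over every field, and $h_{min}(\phi)\geq h_{geo}(\phi)\geq4\log3$.
\end{thm}

\begin{proof}
By \eqref{eqn HF vanishes}, the algebraic intersection number of $A$ and $B$ is zero. Since $W$ is simply connected and $n\geq3$, the Whitney trick gives a compactly supported smooth isotopy that moves $B$ off $A$. Hence $\tau_A$ and $\tau_B$ are smoothly isotopic to maps with disjoint supports, and $\phi$ is smoothly trivial.

Fix a field, and let $(G_0,G_1)$ be as in (F2). By \eqref{eqn HF vanishes} and (F3), the numbers $\dim HF(A,L)$ and $\dim HF(B,L)$ do not change when we apply $\tau_A^{\pm1}$ or $\tau_B^{\pm1}$ to $L$. By (F3) again, each letter of $\phi^k$ increases the dimension of the Floer cohomology with $G_0$ by at most a fixed constant. So $\dim HF(G_0,\phi^k(G_1))=O(k)$, and $h_{cat}(\phi)=0$.

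For a Lagrangian sphere $L\subset P$, put $a(L)=\hf(A,L)$ and $b(L)=\hf(B,L)$. Suppose that $a(L)\geq b(L)$, and let $L'=\tau_A^{\pm1}(L)$. Then $a(L')=a(L)$, and Lemma \ref{lem twisted sequence} and \eqref{eqn four} give
\[b(L')\geq4a(L)-b(L)\geq3a(L).\]
In particular, $b(L')\geq a(L')$. The same holds with the roles of $A$ and $B$ exchanged. We start from $L=B$, for which $a=4$ and $b\leq2$. The letters of $\phi^k$ alternate between $A$ and $B$, so each one multiplies $\max\{a,b\}$ by at least $3$. By \eqref{eqn twisted bound},
\[i\big(\phi^k(B),A\big)\geq a\big(\phi^k(B)\big)\geq4\cdot3^{4k}.\]
Thus $h_{geo}(\phi)\geq4\log3$, and Lemma \ref{lem lower bound} completes the proof.
\end{proof}

\section{The case of Milnor fibers of type $A$}
\label{section Milnor}
In this section, we obtain the sharp upper bound without passing to iterates. We realize a braid by an efficient map of the plane and lift it to the Milnor fiber. The lift is not compactly supported, and we then cut it off at an arbitrarily small cost in entropy.

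\subsection{A model in the plane}

\begin{lem}
\label{lem plane}
Let $\beta$ be a braid on $m+1$ strands, and let $\epsilon>0$. Then $\beta$ is represented by a compactly supported area-preserving diffeomorphism $f$ of $(\C,Z)$, with $|Z|=m+1$, such that
\begin{enumerate}
\item $f$ is a Euclidean motion near each point of $Z$, and
\item $\|Df\|\leq e^{h(\beta)+\epsilon}$ everywhere, for some Riemannian metric.
\end{enumerate}
\end{lem}

\begin{proof}
Cut the marked disk along the reducing curves of $\beta$, and collapse every boundary circle to a new marked point. By the Nielsen--Thurston theorem \cite{FLP}, the induced mapping class has a representative of the following form. On a periodic component, it is an isometry of a metric that is flat near the marked points. On a pseudo-Anosov component, it is affine for a flat metric with cone points, with derivative $\pm\mathrm{diag}(e^c,e^{-c})$ in natural coordinates $(x,y)$, where $0<c\leq h(\beta)$. Here we distribute the stretching evenly over each cycle of components.

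Near a cone point or a marked point of a pseudo-Anosov component, the map is the time-one map of the Hamiltonian $cxy$ followed by an isometry. Let $\rho$ be the distance to the point. Replace $cxy$ by $\eta(\rho)\,cxy$, where $0\leq\eta\leq1$, $\eta=0$ near $0$, and $\eta=1$ beyond a small radius. If $\eta$ varies slowly as a function of $\log\rho$, then $\rho\eta'$ and $\rho^2\eta''$ are small, and the Hessian of the new Hamiltonian has norm at most $c+\epsilon/2$. By Gronwall's inequality, the modified map has derivative of norm at most $e^{c+\epsilon/2}$ in the flat metric. It preserves area, and it is an isometry near all cone points and marked points.

Remove round disks of a common small radius around the new marked points. Glue in annuli along the reducing curves and the outer boundary, and extend the map over them by twists $(\rho,\theta)\mapsto(\rho,\theta+\vartheta(\rho))$. We choose the functions $\vartheta$ so that the result represents $\beta$ and is the identity near the outer boundary. At the remaining cone points and marked points, use symplectic polar coordinates as smooth charts. In these charts, the map is a rotation. By Moser's theorem, we can identify the resulting smooth disk with a round disk in $\C$, preserving area, so that the charts at the marked points become standard near their centers. This gives $f$ satisfying (1).

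On the invariant annuli and on small invariant disks around the special points, $\|Df^k\|$ grows at most linearly. Hence $\|Df^k\|\leq e^{k(h(\beta)+\epsilon)}$ for some $k$, in any fixed smooth metric. The metric $\sum_{j=0}^{k-1}e^{-2j(h(\beta)+\epsilon)}|Df^j(\cdot)|^2$ satisfies (2).
\end{proof}

\subsection{Lifting to the Milnor fiber}
\label{subsection lift}
On $\C^n$, put $q(x)=\sum x_l^2$ and $\mu(x)=|\re x\wedge\im x|$. The function $\mu$ is the norm of the moment map of $O(n)$, and the level sets of $(q,\mu)$ are the $O(n)$-orbits. Let
\[Y:=T^*S^{n-1}=\{(u,v)\in\R^n\times\R^n:|u|=1,\ u\cdot v=0\},\qquad\lambda_Y=v\,du.\]
Where $q=se^{\sqrt{-1}\theta}\neq0$, write $e^{-\sqrt{-1}\theta/2}x=x'+\sqrt{-1}\,x''$, and put $(u,v)=(x'/|x'|,-|x'|x'')\in Y$. In the local coordinates $(s,\theta,u,v)$, we have $\mu=|v|$, and the standard Liouville form is
\[\lambda_{std}=\lambda_Y+\tfrac14\sqrt{4\mu^2+s^2}\,d\theta.\]

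Given $\delta>0$, choose a nondecreasing function $\kappa(s)$ that equals $s$ near $0$ and is constant for $s\geq\delta$. Choose a function $\eta(\mu)$ that equals $1$ near $0$ and vanishes for $\mu\geq1$. Define
\[\lambda_0:=\lambda_Y+\tfrac14\sqrt{4\mu^2+\kappa(s)^2\eta(\mu)^2}\,d\theta.\]
The difference $\lambda_0-\lambda_{std}$ vanishes near the origin. Near the rest of $q^{-1}(0)$, it is a smooth multiple of $s^2d\theta$. So $\lambda_0$ is a smooth $O(n)$-invariant form on $\C^n$.

On the \emph{flat region} $\{s\geq\delta\}\cup\{\mu\geq1\}$, we have $\lambda_0=\lambda_Y+b\,d\theta$, where $b=\frac14\sqrt{4\mu^2+\kappa(\delta)^2\eta(\mu)^2}$ is a smooth function of $\mu^2$. There, the kernel of $d\lambda_0$ is a flat connection for $q$. For $s>0$, it is spanned by $\partial_s$ and
\[\Xi:=\partial_\theta+X_b.\]
Here $\partial_\theta=\frac{\sqrt{-1}}2x$, and $X_b$ is the Hamiltonian vector field of $b$ for the standard form, which is tangent to the $O(n)$-orbits. Thus $\Xi$ is smooth on all of $\C^n$. Its flow covers the rotations of the $q$-plane and commutes with $O(n)$. It preserves $d\lambda_{std}$, $s$, $\mu$ and $d\theta$, and hence $d\lambda_0$. Finally, the flat connection identifies $\{\mu\geq1\}$ with $\C\times Y_{\geq1}$, where subscripts on $Y$ indicate the range of $\mu$. Since $b=\mu/2$ there, $\lambda_0$ vanishes on the connection, and it becomes the pullback of $\lambda_Y$.

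Let $\mathcal P$ be the convex set of smooth maps $p:\C\to\C$ that are holomorphic near infinity and satisfy $p(z)/z^{m+1}\to1$. Let $\mathcal P^\circ\subset\mathcal P$ consist of those that are holomorphic with nonzero derivative near each zero. Put
\[W_p:=\{(x,z)\in\C^n\times\C:q(x)=p(z)\}.\]
For a polynomial $p\in\mathcal P^\circ$, this is the Milnor fiber of type $A_m$.

Let $f$ and $Z$ be as in Lemma \ref{lem plane}. Fix $p\in\mathcal P^\circ$ with zero set $Z$, such that $p(z)=z-z_j$ near each $z_j\in Z$. Choose $\delta$ so small that $\{|p|\leq2\delta\}$ consists of round disks on which $p$ has this form and $f$ is a Euclidean motion. Equip $W_p$ with the form $\lambda_0+c\lambda_\C$, where $\lambda_\C$ is the standard Liouville form of the $z$-plane and $c$ is large. There is a unique compactly supported function $\gamma:\C\to\C$ with
\[p\circ f=e^\gamma p,\]
and $\gamma$ is an imaginary constant on each of the disks. Define $\tilde f:W_p\to W_p$ by $\tilde f(x,z)=(\tilde x,f(z))$, where
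\begin{itemize}
\item if $|p(z)|\geq\delta$, then $\tilde x$ is the parallel transport of $x$ along the path $e^{t\gamma(z)}p(z)$, $0\leq t\leq1$;
\item if $|p(z)|\leq2\delta$, then $\tilde x$ is the image of $x$ under the flow of $\Xi$ for the time $\im\gamma(z)$.
\end{itemize}
The paths in the first case stay in $\{s\geq\delta\}$, and the two definitions agree on the overlap. Both preserve the pullback of $d\lambda_0$. In the first case, this is because points move along its kernel. Hence $\tilde f$ is symplectic. It commutes with $O(n)$, preserves $\mu$, and is the identity for large $|z|$. On $\{\mu\geq1\}\cong\C\times Y_{\geq1}$, the symplectic form is a product and $\tilde f=f\times\id$.

The group of compactly supported area-preserving diffeomorphisms of the plane is connected. Choose a path $f_t$ in it from $\id$ to $f$, generated by a compactly supported Hamiltonian $h_t$ for the form $c\,\omega_\C$. Germs of area-preserving embeddings retract onto Euclidean motions, so we may assume that each $f_t$ is a Euclidean motion near each point of $Z$. Let $\sigma(\mu)$ be a function that equals $0$ for $\mu\leq1$ and $1$ for large $\mu$. Then
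\[\phi_\sigma:=\tilde f\circ\big(\text{time-one map of }\sigma(\mu)h_t(z)\big)^{-1}\]
is a compactly supported symplectic automorphism of $W_p$.

\begin{lem}
\label{lem monodromy}
The manifold $W_p$ is symplectomorphic to the completed Milnor fiber, in such a way that $\phi_\sigma\sim\phi_\beta$ for every $\sigma$.
\end{lem}

\begin{proof}
The class of $\phi_\beta$ is the monodromy of the Milnor fibers along a loop of polynomials whose roots trace $\beta$ \cite{KS}. We deform this description into ours.

Consider a compact family of maps $p'\in\mathcal P^\circ$ and the forms $(1-t)\lambda_{std}+t\lambda_0+c\lambda_\C$, for $t\in[0,1]$. Their differentials are symplectic on the fibers of $z$, and K\"ahler near the critical points. For large $R$ and then large $c$, they therefore make $\{|z|\leq R,\ \mu\leq R\}\subset W_{p'}$ a Liouville domain with corners. Indeed, the Liouville vector field points outward along $|z|=R$ because $c$ is large. It points outward along $\mu=R$ because, by $O(n)$-invariance, the derivative of $\mu$ along it is $\mu$. For $t=1$, flatness shows that $W_{p'}$ itself is the completion.

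Near the boundary, the same construction works for compact families in $\mathcal P$. Since $\mathcal P$ is convex, this trivializes the family of contact boundaries, uniquely up to homotopy. The theorems of Gray and Moser then assign a compactly supported mapping class to each loop in $\mathcal P^\circ$. This class is invariant under deformations of the loop and of the parameters. For $t=0$ and a loop of polynomials, it is the usual monodromy. Every element of $\mathcal P^\circ$ is uniquely of the form $e^wp_0$, where $p_0$ is a monic polynomial and $w$ vanishes at infinity. Scaling $w$ to zero deforms any loop into the loop of polynomials with the same zeros.

So we may compute with $t=1$ and with any loop whose zeros trace $\beta$. Take the path $p\circ f_\tau^{-1}$ followed by the path $(e^{\tau\gamma}p)\circ f^{-1}$, where $0\leq\tau\leq1$. These maps lie in a convex subset of $\mathcal P$ whose members agree with $p$ outside a fixed disk. Over that subset, the ends $\{\mu\geq1\}\cup\{|z|\gg1\}$ are canonically identified, together with their Liouville forms. The family is symplectically trivialized by $(x,z)\mapsto(x,f_\tau(z))$ along the first path, and by the formula for $\tilde f$, with $\tau\gamma$ in place of $\gamma$, along the second. On $\{\mu\geq1\}$, these maps are $f_\tau\times\id$ and $f\times\id$, respectively. After precomposition with the inverse of the flow of $\sigma h_\tau$, they agree with the canonical identification outside a compact set. The final map is $\phi_\sigma$.
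\end{proof}

\subsection{Cutting off the lift}
Where $0<\sigma<1$, the map $\phi_\sigma$ runs through an isotopy from $f$ to the identity, and we have no control over the entropy along this isotopy. We make this region a thin wall, and we add a slow motion in the fibers so that no orbit spends much time in it.

\begin{lem}
\label{lem cutoff}
We have $h_{min}(\phi_\beta)\leq h(\beta)+3\epsilon$.
\end{lem}

\begin{proof}
Let $D\subset\C$ be a round disk centered at $0$ whose interior contains the supports of all $h_t$. For $a\in[0,1]$, put
\[f^{[a]}:=f\circ(\text{time-one map of }a\,h_t)^{-1}.\]
Then $f^{[0]}=f$ and $f^{[1]}=\id$. Let $C\geq1$ bound $\|Df^{[a]}\|$ for all $a$, in the metric of Lemma \ref{lem plane}.

\smallskip
\emph{Step 1: the slow motion.}
Let $G$ be a function supported in the interior of $Y_{[1,3]}$ that equals $v_1$ on $Y_{[3/2,5/2]}$. In the latter region, up to the direction of time, its Hamiltonian flow is
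\[\dot u=e_1-u_1u,\qquad\dot v=u_1v-v_1u.\]
Hence $(\log\mu)'=u_1$ and $(\log\mu)''=1-u_1^2$. Along an orbit, $\log\mu$ is thus $1$-Lipschitz, and it is either strictly convex or linear with slope $\pm1$. So an orbit segment of duration $t_0:=\log(5/4)$ meets $\{\mu=2\}$ at most twice.

Let $\chi$ be the time-$t_0/k$ map of $G$, where $k$ is so large that
\begin{equation}
\label{eqn choice of k}
(2n-2)\log\max\|D\chi\|+\tfrac2k\log C\leq\epsilon.
\end{equation}
Among any $k$ consecutive points of an orbit of $\chi$, at most two satisfy $\mu=2$. By compactness, there is $\delta'\in(0,1/2)$ such that at most two satisfy $|\mu-2|\leq\delta'$. Hence every $\chi$-invariant probability measure gives the wall $\{|\mu-2|\leq\delta'\}$ mass at most $2/k$.

Choose $\sigma$ with values in $[0,1]$, equal to $0$ for $\mu\leq2-\delta'$ and to $1$ for $\mu\geq2+\delta'$. On $D\times Y_{[1,3]}$, consider the skew product
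\[\Phi(z,y):=\big(f^{[\sigma(\mu(y))]}(z),\,\chi(y)\big).\]
The Lyapunov exponents of an ergodic measure of $\Phi$ consist of $2n-2$ exponents of $\chi$ and two exponents along $D$. The last two have sum zero. Outside the wall, the first component of $\Phi$ is $f$ or $\id$, so the larger of the two is at most $h(\beta)+\epsilon+\frac2k\log C$. By (E1), (E4) and \eqref{eqn choice of k},
\begin{equation}
\label{eqn skew product}
h_{top}(\Phi)\leq h(\beta)+2\epsilon.
\end{equation}

\emph{Step 2: a symplectic approximation of $\Phi$.}
For $R\geq1$, put $\sigma_R(\mu)=\sigma(\mu/R)$ and $G_R(u,v)=R\,G(u,v/R)$. Choose a compactly supported function $\zeta(|z|)$, with values in $[0,1]$, that equals $1$ on $D$. Define
\[\psi_R:=\big(\text{time-}t_0/k\text{ map of }\zeta\,G_R\big)\circ\phi_{\sigma_R}.\]
By Lemma \ref{lem monodromy}, $\psi_R\sim\phi_\beta$. It is the identity on $\{\mu\geq3R\}$. The rest of $W_p$ is the union of three closed invariant sets, which we treat separately.

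On $\{\mu\leq R\}$, we have $\psi_R=\tilde f$. This map has the factor $f\times\id$ on $\C\times[0,R]$. The fibers of the factor map are $O(n)$-orbits. Since $\tilde f$ commutes with $O(n)$, its iterates are equicontinuous on each fiber. By (E5) and (E4), the entropy on this set is at most $h_{top}(f)\leq h(\beta)+\epsilon$.

On $(\C\setminus\Int(D))\times Y_{[R,3R]}$, the map $\psi_R$ preserves $|z|$ and $G_R$. On a common level set, it is the product of a circle rotation and the flow of $G_R$ for a time at most $t_0/k$. The entropy on this set is at most $h_{top}(\chi)\leq\epsilon$.

Finally, identify $D\times Y_{[R,3R]}$ with $D\times Y_{[1,3]}$ by rescaling $v$. The symplectic form becomes $c\,\omega_\C+R\,d\lambda_Y$, and the time-$t_0/k$ map of $G_R$ becomes $\id\times\chi$. The Hamiltonian vector field of $\sigma_Rh_t$ becomes
\[\sigma X_{h_t}+R^{-1}h_tX_\sigma.\]
Hence $\psi_R\to\Phi$ in the $C^\infty$-topology as $R\to\infty$. Near $\partial D$, all these maps equal $\id\times\chi$. Near each boundary component of $Y_{[1,3]}$, they equal $f\times\id$ or $\id$. So they extend, together with the convergence, to the product of $S^2\supset D$ with the double of $Y_{[1,3]}$. The extension of $\Phi$ still satisfies \eqref{eqn skew product}. By (E3), the entropy on the third set is at most $h(\beta)+3\epsilon$ for large $R$. Now (E1) completes the proof.
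\end{proof}

\begin{thm}[=Theorem \ref{thm braid intro}]
\label{thm braid}
For all $n\geq2$ and every braid $\beta$, with coefficients in $\Z/2$,
\[h_{cat}(\phi_\beta)=h_{geo}(\phi_\beta)=h_{min}(\phi_\beta)=h(\beta).\]
If $n=2$, then $h_{cat}(\phi)=h_{min}(\phi)$ for every compactly supported symplectic automorphism $\phi$ of the Milnor fiber.
\end{thm}

\begin{proof}
Let $b_1,\dots,b_m$ be the standard chain of arcs through the marked points, and let $S_1,\dots,S_m$ be the corresponding Lagrangian spheres. Khovanov and Seidel \cite[Theorem 1.3]{KS} proved that
\[\dim HF\big(S_i,\phi_\beta^k(S_j);\Z/2\big)=2\,I\big(b_i,\beta^k(b_j)\big),\]
where $I$ is the geometric intersection number of arcs, with common endpoints counting $1/2$. The chain fills the marked disk. By Thurston's theory \cite{FLP}, the maximum of the right-hand side over $i$ and $j$ has exponential growth rate $h(\beta)$. By (F1), Theorem \ref{thm main}, and Lemma \ref{lem cutoff} with $\epsilon\to0$,
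\[h(\beta)\leq h_{cat}(\phi_\beta)\leq h_{geo}(\phi_\beta)\leq h_{min}(\phi_\beta)\leq h(\beta).\]
For $n=2$, Wu \cite{Wu} proved that every compactly supported symplectic automorphism is isotopic to some $\phi_\beta$. This gives the last assertion.
\end{proof}

\end{document}
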